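\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\CC{{\mathcal C}}
\newcommand\M{{\mathcal M}}
\newcommand\OO{{\mathcal O}}
\newcommand\QQ{{\mathcal Q}}
\newcommand\RR{{\mathcal R}}
\newcommand\TT{{\mathcal T}}
\newcommand\U{{\mathcal U}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\op{{\mathrm{op}}}

\begin{document}

\title[Grothendieck rings of quantum groups]{Non-semisimple braided categories with the Grothendieck ring of a quantum group}
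\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kazhdan and Wenzl, the fusion rules of $SL_n$ determine a semisimple tensor category up to a quantum parameter and a cocycle. We prove a theorem of this kind for braided categories of every Lie type without assuming semisimplicity. If a braided tensor category is generated by its simple objects and has the Grothendieck ring of a quantum group at a complex root of unity, or of a simply connected simple group in positive characteristic, then it is a cocycle twist of such a representation category.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{KW} Kazhdan and Wenzl showed that a semisimple rigid monoidal category with the fusion rules of $SL_n$ is, up to a $3$-cocycle, the representation category of a quantum group. For ribbon categories the corresponding problem was solved by Tuba and Wenzl~\cite{TW} for the orthogonal and symplectic groups, and by Martirosyan and Wenzl~\cite{MW} for $G_2$; see also~\cite{CGY}. These results depend on the type and assume semisimplicity. They leave open what happens for Lusztig's quantum groups at roots of unity and for algebraic groups in characteristic $p$. There the Grothendieck ring records only composition factors, and it is not clear that it should know anything about extensions. The recognition theorems for non-semisimple categories that we are aware of, such as those in~\cite{CLR}, start from additional structure.

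In this paper we show that in the braided case the Grothendieck ring is enough, in every Lie type. Suppose a braided tensor category has the same Grothendieck ring, with its basis of simple objects, as a quantum group at a complex root of unity. Then its simple objects generate the representation category of the quantum group at a root of unity of the same order, twisted by a cocycle on the finite group $P/Q$. A simply connected simple group in any positive characteristic is recovered in the same way. We do not assume a highest weight structure, or the existence of standard or projective objects, a fiber functor or a pivotal structure.

The proof uses several known ideas. Following Deligne~\cite{De}, we look for a fiber functor by passing to modules over a commutative algebra. Our algebra is built from Cartan products, which were used in~\cite{KLV} to recover a reductive group from its Grothendieck semiring, and we divide by torsion modules as in~\cite{AZ}. The two highest components of a tensor product play a key role, as they do in the work of Kazhdan and Lusztig~\cite{KL} and of Neshveyev and Tuset~\cite{NT}. The recursion in Lemma~\ref{lcoef} is a form of the determinantal identity of Fomin and Zelevinsky~\cite{FZ}.

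\smallskip

Section~\ref{sstat} fixes conventions and states the theorem. In Section~\ref{sweight} we construct a weight functor, whose target is not yet known to be semisimple. In Section~\ref{sroots} we prove that a highest weight line has extensions only in the directions of simple roots. This is used in Section~\ref{sconst} to turn certain subquotients into graded vector spaces, and in Section~\ref{saction} to make the quantum group act on them. In Section~\ref{sequiv} a dimension count shows that passing to these subquotients loses nothing.

\section{Quantum groups and their twists}\label{sstat}

Let $k$ be an algebraically closed field. Tensor categories are as in~\cite{EGNO}: they are $k$-linear, abelian, locally finite and rigid, with simple unit. Isomorphisms of Grothendieck rings are required to preserve the bases of simple objects. The subcategory generated by the simple objects consists of the subquotients of finite direct sums of their tensor products.

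Fix an irreducible root system with simple roots $\alpha_i$, fundamental weights $\varpi_i$, root lattice $Q$ and weight lattice $P$. Short roots have square length $2$. We write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$, and call $\lambda$ large when all $\lambda_i$ are large.

For $v\in k^*$ let $\RR_v$ be the category of finite dimensional $P$-graded modules over Lusztig's quantum group with divided powers $E_i^{(n)},F_i^{(n)}$, see \cite[Chapter~31]{Lu}. The coproduct is
$$
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,
$$
where $K_i$ acts on the weight $\lambda$ by $v^{(\alpha_i,\lambda)}$. The simple modules are $L_v(\lambda)$, $\lambda\in P_+$. Choose a symmetric bicharacter $\chi_v$ on $P$ with $\chi_v(\alpha,\lambda)=v^{(\alpha,\lambda)}$ for $\alpha\in Q$, taking $\chi_1=1$. By \cite[Chapter~32]{Lu} there is a braiding that sends a tensor $x\otimes y$ of weights $\beta,\gamma$ to $\chi_v(\beta,\gamma)\,y\otimes x$ plus terms in which $x$ is lowered and $y$ is raised. A quadratic form $\omega\colon P/Q\to k^*$ corresponds to an abelian $3$-cocycle \cite[8.4]{EGNO}. We denote by $\RR_v^\omega$ the result of multiplying the associator and the braiding by this cocycle.

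We will use the following from \cite[23.3, 31.2]{Lu}. The tensor product of a lowest weight Weyl module and a highest weight Weyl module is generated by the product of their extreme vectors. Any vector of weight zero in a module is the image of this generator under a morphism from the product with extreme weights $-\lambda$ and $\lambda$, provided $\lambda$ is large enough.

Consider the following condition on $v$:
\begin{itemize}
\item[(S)] there are arbitrarily large $\lambda$ whose Weyl modules are simple.
\end{itemize}
It holds if $v$ is not a root of unity~\cite{APW}. Thanks to Steinberg modules and the tensor product theorem, it also holds for every root of unity in characteristic zero~\cite{Ne}, for $v=1$ in every characteristic \cite[II.3]{Ja}, and in positive characteristic for $v$ of odd order, prime to $3$ in type $G_2$~\cite{AW}.

\begin{lemma}\label{lS}
Assume $v_0$ satisfies {\rm(S)}, and either $v$ has the same finite order as $v_0$, or no quantum integer $[n]_v$, $n\ge1$, vanishes. Then every Weyl module that is simple for $v_0$ is simple for $v$, and $\RR_v$ is generated by its simple objects.
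\end{lemma}

\bp
The determinant of the contravariant form on an integral Weyl module is a Laurent polynomial over $\Z$ that vanishes in $\mathbb C^*$ only at roots of unity. Hence it is an integer times a monomial times a product of cyclotomic polynomials. If it is nonzero at $v_0$, it is therefore nonzero at elements of the same order and at elements that are not roots of unity. In the remaining case $v^2=1$ and $\operatorname{char}k=0$, and all Weyl modules are simple \cite[33.2]{Lu}.

Let $x$ be a weight vector in a module $X$. Choose a simple module $Y$ having the same weight, and apply the fact quoted above to a vector $\xi\otimes x\in Y^*\otimes X$ of weight zero, using simple Weyl modules. We find that $x$ is in the image of a product of three simple modules.
\ep

\begin{theorem}\label{tmain}
Assume $v_0\in k^*$ satisfies {\rm(S)}, and let $\CC$ be a braided tensor category over $k$ whose Grothendieck ring is isomorphic to that of $\RR_{v_0}$. Then the subcategory of $\CC$ generated by the simple objects is braided equivalent to $\RR_v^\omega$ for some $v$ and $\omega$. If some $[n]_{v_0}$ vanishes, $v$ can be taken of the same order as $v_0$. Otherwise no $[n]_v$ vanishes.
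\end{theorem}

Passing to this subcategory is necessary, since for a rational module $V$ of a group $G$ the groups $G$ and $G\ltimes V$ have the same simple modules. The proof occupies the rest of the paper.

\section{The weight functor}\label{sweight}

From now on we assume that $\CC$ is generated by its simple objects. Denote its braiding by $c$. Let $L(\lambda)$ be the simple object corresponding to $L_{v_0}(\lambda)$, and put $L_i=L(\varpi_i)$. Write $\ch X\in\Z[P]$ for the character of the class corresponding to $X$; it is Weyl invariant. The product $L(\lambda)\otimes L(\mu)$ has the composition factor $L(\lambda+\mu)$ once, and its other factors are lower. In particular, $\CC$ is generated by the $L_i$ and graded by $P/Q$. Fix a homomorphism $h\colon P\to\Z$, the \emph{height}, which is positive on the simple roots and injective on the support of each $\ch L_i$.

An ind-object is a \emph{cone of weight $\lambda$} if it has the factor $L(\lambda)$, its \emph{top}, exactly once, and all other factors have smaller height. Tensor products of cones are cones. Let $A_\lambda$ be the largest cone in the injective hull of $L(\lambda)$ in $\operatorname{Ind}\CC$. Its socle is $L(\lambda)$, and
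\begin{equation}\label{econe}
\dim\Hom(X,A_\lambda)=1\ \text{ for every cone $X$ of weight $\lambda$,}
\end{equation}
the nonzero morphisms being nonzero on the top.

This gives products $A_\lambda\otimes A_\mu\to A_{\lambda+\mu}$. We normalize them so that $A=\bigoplus_\lambda A_\lambda$ receives a homomorphism, nonzero in every degree, from the braided tensor product of the tensor algebras of the $L_i$. By \eqref{econe}, $A$ is then associative, and commutative up to a bicharacter on $P$. So $A$ is a commutative algebra in the category of $P$-graded ind-objects, once the braiding is divided by this bicharacter. We write products of subobjects by juxtaposition. Note that the morphism
\begin{equation}\label{eadj}
A_\mu\to A_{\mu+\lambda}\otimes L(\lambda)^*
\end{equation}
adjoint to the product is injective, because it is nonzero on the socle.

Graded right $A$-modules form a monoidal category, the left action on $M$ being defined by $c_{A,M}$. Put $F(X)=X\otimes A$, and let $\OO(\beta)$ be the shift of $A$ with $\OO(\beta)_\nu=A_{\nu+\beta}$. We call the $\OO(\beta)$ \emph{lines}. The free module functor is central \cite[8.8]{EGNO}: if $N=F(X)$ or $N=\OO(\beta)$, the braiding induces isomorphisms
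\begin{equation}\label{ecentral}
M\otimes_AN\cong N\otimes_AM,\quad\text{natural in }M.
\end{equation}

Call a module \emph{negligible} if each of its finite length subobjects is killed by some $L(\lambda)\subset A$. As $L(\lambda+\mu)\subset L(\lambda)L(\mu)$, these modules form a localizing subcategory, and it is a tensor ideal. If $M'\subset M$ and $ML(\lambda)\subset M'$, then multiplication by $L(\lambda)$ on $M'\otimes_AN$ factors through $M\otimes_AN$. Passing to unions, we see that tensoring on either side preserves morphisms with negligible kernel and cokernel. Hence the quotient category $\QQ$ is monoidal, with tensor product preserving colimits. Every nonzero right ideal of $A$ contains some $L(\lambda)$, so the lines are simple in $\QQ$. They are pairwise non-isomorphic, as is seen from the socles.

\begin{lemma}\label{lfinite}
For $X\in\CC$ the object $F(X)\in\QQ$ has finite length, and all its subobjects are rigid. It has an increasing filtration indexed by $\Z$ such that the composition factors of the $n$-th layer are lines $\OO(\beta)$ with $h(\beta)=n$. In $F(L(\lambda))$ the line $\OO(\lambda)$ occurs once, and the other lines have smaller height.
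\end{lemma}

\bp
For a module $M$ let $M^{\le n}_\nu$ be the largest subobject of $M_\nu$ whose factors have height at most $h(\nu)+n$. This defines a submodule $M^{\le n}$. For $M=F(X)$ the filtration is finite. Indeed, a nonzero subobject $Z\subset X\otimes A_\nu$ gives a nonzero morphism $X^*\otimes Z\to A_\nu$, so $X^*\otimes Z$ has the factor $L(\nu)$.

The $n$-th layer is a union of modules $N$ such that $N^{\le n}=N$, $N^{\le n-1}=0$, and $N$ is generated by a finite length object $Z\subset N_\nu$ for some $\nu$. More precisely, it is the sum of such modules. We claim that $N$ has finite length in $\QQ$, its factors being lines of height $n$. Take a simple $L(\kappa)\subset Z$, so that $h(\kappa-\nu)=n$. Let $N'$ be the preimage of $(N/L(\kappa)A)^{\le n-1}$ in $N$. The module $N/N'$ is of the same kind as $N$, with a shorter generating object, so by induction it suffices to consider $N'$. Each $N'_{\nu+\mu}$ is either zero or a cone with socle $L(\kappa+\mu)$. If one of them is zero, $\mu\in P_+$, then so are all higher ones, and $N'$ is negligible. Otherwise, by \eqref{econe}, there are unique embeddings $N'_{\nu+\mu}\to A_{\kappa+\mu}$ compatible with the maps from $L(\kappa)\otimes A_\mu$. They form a module map, and $N'\cong\OO(\kappa-\nu)$ in $\QQ$. This proves the claim. It also shows that the highest layer of $F(L(\lambda))$ is $\OO(\lambda)$.

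It remains to prove that the layers have finite length. The free modules are rigid, hence flat, and they generate $\QQ$. Therefore extensions of flat objects are flat, and an exact sequence with flat quotient stays exact after tensoring. It follows that the kernel of an epimorphism $M\to N$ of rigid objects is rigid, with dual the cokernel of $N^*\to M^*$. Since the unit is simple, a rigid object is not a directed union of proper subobjects. So the highest nonzero layer of a rigid subobject of $F(X)$ has finite length. Removing its lines one at a time we stay among rigid objects, and induction on the number of layers finishes the proof.
\ep

Let $\M$ consist of the subquotients of finite sums of the objects $F(X)\otimes\OO(\beta)$. It is an abelian monoidal category with biexact tensor product, and its objects have a canonical filtration by height.

\begin{lemma}\label{lchar}
The multiplicity of $\OO(\beta)$ in $F(X)$ is the coefficient of $e^\beta$ in $\ch X$.
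\end{lemma}

\bp
The multiplicities define a ring homomorphism $\ch'$ to $\Z[P]$. Take a composition series $(M_b)_b$ of $F(L_i)$, with factors $\OO(\beta_b)$. By \eqref{ecentral} and the commutativity of $A$ we have $M_bF(L_i)=F(L_i)M_b$ in $F(A)$. So in the algebra generated by $F(L_i)$ the ideal generated by $M_b$, taken modulo the preceding one, is generated as a right ideal by one line. Hence $\ch'$ of the product $L_i^n\subset A$ is bounded coefficientwise by the $n$-th complete symmetric polynomial in the $e^{\beta_b}$. As $L(\lambda)\subset\prod_iL_i^{\lambda_i}$, the coefficients of $e^{-\lambda}\ch'L(\lambda)$ in any fixed height are bounded independently of $\lambda$. The same is true for $\ch$.

Suppose $\ch'\ne\ch$. Let $-d<0$ be the largest height occurring in any of the differences $e^{-\lambda}(\ch'-\ch)L(\lambda)$, and let $\delta(\lambda)$ be the part of height $-d$. Lower factors of $L(\lambda)\otimes L(\mu)$ do not contribute in this height, so $\delta(\lambda+\mu)=\delta(\lambda)+\delta(\mu)$. A bounded additive function is zero, a contradiction.
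\ep

Let $\U\subset\M$ consist of the direct sums $Y=\bigoplus_\beta Y_\beta$ in which $Y_\beta$ has no factors other than $\OO(\beta)$. In $\U$ we write $k_\beta$ for $\OO(\beta)$. The semisimple objects of $\U$ form the category of $P$-graded vector spaces. Let $W(X)$ be the associated graded object of $F(X)$. By the choice of $h$ we have $W(L_i)\in\U$. Thus we obtain an exact faithful monoidal functor $W\colon\CC\to\U$ with the following properties.
\begin{itemize}
\item[(W1)] The length of $W(X)_\beta$ is the coefficient of $e^\beta$ in $\ch X$.
\item[(W2)] The braiding maps $W(X)_\beta\otimes W(Y)_\gamma$ into the sum of $W(Y)_\gamma\otimes W(X)_\beta$ and of components $W(Y)_{\gamma'}\otimes W(X)_{\beta'}$ with $h(\beta')<h(\beta)$. If $W(X)_\beta$ and $W(Y)_\gamma$ are lines, the first component is $\chi(\beta,\gamma)$ times the flip, for a fixed bicharacter $\chi$.
\end{itemize}
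The first part of (W2) is the naturality in \eqref{ecentral}. For the second, note that the isomorphisms \eqref{ecentral} for the pairs $(\OO(\beta),F(Y))$ and $(F(Y),\OO(\beta))$ are mutually inverse. So on subquotients that are lines they are given by the braiding of the shifts.

For a cone $X$ of weight $\lambda$ we denote the line $W(X)_\lambda$ by $u_\lambda$, or simply $u$. We call the map $W(X)\to u$ the \emph{top projection}.

We next factor $W$ through $\M$ using only (W1) and (W2). The top projections give a homomorphism from $W(A)$ onto the twisted monoid algebra $\bigoplus_{\lambda\in P_+}u_\lambda$, which extends to a twisted group algebra $D$ of $P$. Let $\Phi(M)$ be the degree zero part of $W(M)\otimes_{W(A)}D$. By (W2), the left action of $W(A)$ on this tensor product factors through $D$, so $\Phi$ is monoidal. Since the $u_\lambda$ are invertible in $D$, the argument used for $\otimes_A$ shows that $\Phi$ descends to $\QQ$. We have $\Phi F=W$ and $\Phi(\OO(\beta))=k_\beta$. Being right exact and preserving the length of $F(X)$, the functor $\Phi$ is exact and faithful on $\M$.

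The category $\CC^\op$, with braiding $c_{Y,X}$, has the same Grothendieck ring, and $W^\op$ satisfies (W1) and (W2). So the same construction gives a second factorization of $W$:
$$
\CC\to\M^-=\M\to\U,\qquad \CC\to\M^+=\M(\CC^\op)^\op\to\U.
$$
One should think of $\M^\pm$ as the representations of two opposite Borel subgroups. Every statement below has a dual version, obtained by passing to $\CC^\op$. This exchanges the signs, and subobjects with quotients.

A subobject of $W(X)$ is \emph{$\pm$-stable} if it comes from a subobject in $\M^\pm$, and \emph{bistable} if both hold. Stability is preserved by sums, intersections and tensor products, and by images and preimages under morphisms of $\M^\pm$. The part of height $\le n$ is $-$-stable, and the part of height $\ge n$ is $+$-stable. In particular, top projections come from $\M^-$ and the inclusions of the lines $u$ come from $\M^+$. The following facts are immediate from the construction.
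\begin{itemize}
\item[(a)] Lines are central in $\M^\pm$. If $Y$ is $-$-stable, then $c(Y\otimes W(X))=W(X)\otimes Y$.
\item[(b)] A $-$-stable $Y\subset W(X)$ is, up to the factor $u_\nu$, the image of $W(Z)$ under the top projection in the second factor, for some finite length $Z\subset X\otimes A_\nu$.
\item[(c)] A nonzero morphism $\varphi\colon F(X)\to\OO(\mu)$ is represented by a module map $\psi\colon X\otimes J\to A$ of degree $\mu$, where $J$ is a nonzero ideal. If $L(\nu)\subset J$, then on $W(X\otimes L(\nu))$ the map $W(\psi)$ followed by the top projection is the tensor product of $\Phi(\varphi)$ and the top projection.
\end{itemize}

\section{Simple roots}\label{sroots}

The weights $\varpi_i$ and $\varpi_i-\alpha_i$ occur in $W(L_i)$ once, and all other weights are lower than the second of them. Denote the two lines by $u_i$ and $x_i$. Their sum $S_i$ is $+$-stable. By (W2), the lines $u_\lambda$ commute with all weight components of $W(A)$, and $S_i$ commutes with $W(X)$ for every $X\subset A$.

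\begin{lemma}\label{lmono}
Fix $i$. Every monomial in $x_i$ and the $u_j$ is nonzero in $W(A)$. The space $W(L(\lambda))_{\lambda-n\alpha_i}$ is either zero or such a monomial, and it is nonzero for $n=\lambda_i$.
\end{lemma}

\bp
We have $L(\lambda)\subset\prod_jL_j^{\lambda_j}$, and the weight $\lambda-n\alpha_i$ of this product is spanned by a single monomial. It occurs in $L(\lambda)$ for $n=\lambda_i$ by Weyl invariance. By (S), for arbitrarily large $\lambda$ it occurs for all $0\le n\le\lambda_i$. Every monomial divides one of the monomials obtained in this way.
\ep

We can now find the parameters. Put $\theta(\lambda)=\chi(\lambda,\lambda)$ and $b(\lambda,\mu)=\chi(\lambda,\mu)\chi(\mu,\lambda)$. Composing the product on $A_\lambda\otimes A_\lambda$ with $c$ multiplies it by $\theta(\lambda)$. Let $\lambda\in P_+$ have $\lambda_i=1$, and let $z=W(L(\lambda))_{\lambda-\alpha_i}$. Then $z^2\ne0$, and $c$ acts on $z\otimes z$ by $\theta(\lambda-\alpha_i)$, since $\lambda-2\alpha_i$ is not a weight. Hence $\theta(\lambda-\alpha_i)=\theta(\lambda)$, that is, $b(\lambda,\alpha_i)=\theta(\alpha_i)$. As $b$ is a bicharacter, it follows that
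$$
b(\lambda,\alpha_i)=\theta(\alpha_i)^{\lambda_i}\quad\text{for all }\lambda\in P.
$$
Let $v$ be either square root of the value of $\theta$ on a short simple root. The symmetry of $b$ gives $\theta(\alpha_i)=v^{(\alpha_i,\alpha_i)}$ for all $i$. Therefore $\omega(\lambda)=\theta(\lambda)/\chi_v(\lambda,\lambda)$ is a quadratic form on $P/Q$. We replace $\CC$ by its twist by $\omega^{-1}$, which does not change the Grothendieck ring. Now $\chi/\chi_v$ is alternating. After rescaling the isomorphisms $k_\beta\otimes k_\gamma\cong k_{\beta+\gamma}$ by a bicharacter, we may assume that
\begin{equation}\label{echi}
\chi=\chi_v.
\end{equation}

\begin{lemma}\label{ldom}
If $X\in\CC$ and $W(X)$ has a $+$-stable line of weight $\mu$, then $\mu$ is dominant.
\end{lemma}

\bp
We prove the dual statement, for a nonzero morphism $F(X)\to\OO(\mu)$. Take $\psi$ and $L(\nu)\subset J$ as in (c), and let $z=W(L(\nu))_{\nu-\nu_i\alpha_i}$. Then
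$$
\psi(W(X)_\mu\otimes z)\,u_\nu=\psi(W(X)_\mu\otimes u_\nu)\,z=u_{\nu+\mu}z\ne0 .
$$
So $A_{\nu+\mu}$ has the weight $\nu+\mu-\nu_i\alpha_i$, and by Weyl invariance also the weight $\nu+\mu-\mu_i\alpha_i$. Since it is a cone, $\mu_i\ge0$.
\ep

We do not yet know that multiplication by $u_\lambda$ is injective on $W(A)$. Let $\TT\subset W(A)$ be the sum of the subobjects killed on the right by some $u_\lambda$. It is a $+$-stable two-sided ideal. Put $\bar A=W(A)/\TT$.

\begin{lemma}\label{lsocle}
Every nonzero $+$-stable subobject of $\bar A_\lambda$ contains $u_\lambda$.
\end{lemma}

\bp
Otherwise $\bar A_\lambda$ contains another $+$-stable line. After multiplication by some $u_\nu$, which we absorb into $\lambda$, it lifts to a $+$-stable line $w\subset W(X)$, where $X\subset A_\lambda$ has finite length, and $w\not\subset\TT$. Its weight $\mu$ satisfies $h(\mu)<h(\lambda)$. By the dual of (c), for large $\nu$ the line $w\otimes u_\nu$ is the image of the top of a cone of weight $\mu+\nu$ under a morphism to $X\otimes L(\nu)$. Such a cone has no nonzero morphisms to $A_{\lambda+\nu}$. So $wu_\nu=0$, a contradiction.
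\ep

For a fixed $i$ we now write $L$, $u$, $x$, $S$, $\varpi$ without the index, and put $\kappa=2\varpi-\alpha_i$. Note that $\kappa_i=0$. Let $K$ be the kernel of the product $L\otimes L\to A_{2\varpi}$. By Lemma~\ref{lmono} and (W1), it is a cone of weight $\kappa$, and its top line $w$ lies in $(u\otimes x)\oplus(x\otimes u)$ and has two nonzero components. Fix a nonzero $\iota\colon K\to A_\kappa$, and consider
$$
\tau=c-\theta(\varpi)\colon L\otimes L\to K.
$$
By (W2), $\tau$ is nonzero both on $u\otimes x$ and on $x\otimes u$. Hence the composition
$$
L\otimes K\subset L\otimes L\otimes L\xrightarrow{\ \iota\tau\otimes1\ }A_\kappa\otimes L\to A_{\kappa+\varpi}
$$
is nonzero on $u\otimes w$. By \eqref{econe} it is proportional to the product map. Restricting it to $W(L)\otimes w\subset W(L)\otimes S\otimes S$, we get
\begin{equation}\label{eexch}
W(L)\,u_\kappa\subset W(\iota K)\,S .
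\end{equation}

\begin{lemma}\label{ltors}
A $+$-stable subobject $Y\subset\TT$ of finite length is killed by some $u_\nu$ with $\nu_i=0$.
\end{lemma}

\bp
Multiplying $Y$ by suitable $u_j$, $j\ne i$, we may assume that $Yu^n=0$. Then $YS^m$ is the sum of the $Yu^ax^{m-a}$ with $a<n$. For large $m$ all its weights have negative $i$-th coordinate. As it is $+$-stable, it vanishes by Lemma~\ref{ldom}. By \eqref{eexch},
$$
Yu_\kappa^mW(L)^m\subset YS^mW(\iota K)^m=0 .
$$
Since \eqref{eadj} is injective, $Yu_\kappa^m=0$.
\ep

Let $A'\subset A$ be the subalgebra generated by the $L_j$.

\begin{proposition}\label{pplane}
Let $E$ be a $+$-stable subobject of length two in the image of $W(A'_\lambda)$ in $\bar A_\lambda$, with weights $\lambda$ and $\lambda-\gamma$. Then $\gamma$ is a multiple of a simple root.
\end{proposition}

\bp
Since $\gamma$ is a nonzero sum of simple roots, there is $i$ with $\gamma_i>0$. Suppose $\gamma\notin\Z\alpha_i$. Put $n=\lambda_i$ and $\mu=\lambda-n\varpi+n\kappa$, so that $\mu_i=0$. By \eqref{eexch}, $Eu_\kappa^n\subset\bar A_\mu S^n$.

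Filter $S^n$ by the $+$-stable subobjects $S_{(m)}=\sum_{a\le m}u^{n-a}x^a$. The $m$-th layer of $\bar A_\mu S^n$ is a quotient of the product of $\bar A_\mu$ and a line. Since $\mu_i=0$, Weyl invariance shows that $\bar A_\mu$ has no weights $\mu-a\alpha_i$ with $a\ne0$. So the monomial $u_\mu u^{n-m}x^m$ survives in this layer. By Lemma~\ref{lsocle} the quotient map is therefore an isomorphism, and every nonzero $+$-stable subobject of the layer has the weight $\mu+n\varpi-m\alpha_i$.

Take the least $m$ such that $Eu_\kappa^n\subset\bar A_\mu S_{(m)}$. If $m>0$, the image of $Eu_\kappa^n$ in the $m$-th layer is a line of weight $\mu+n\varpi-\gamma$, which is impossible. Hence $Eu_\kappa^n=E_0u^n$ for a $+$-stable $E_0\subset\bar A_\mu$ of length two.

Lift $E_0$ to a $+$-stable subobject of finite length in $W(A_\mu)$, and kill its intersection with $\TT$ using Lemma~\ref{ltors}. We get a $+$-stable $E_1\subset W(X)$, $X\in\CC$, of length two, with weights $\mu'$ and $\mu'-\gamma$, where $\mu'_i=0$. Let $u'\subset E_1$ be the line of weight $\mu'$. By (a) there is an isomorphism $E_1\otimes u'\cong u'\otimes E_1$ in $\M^+$, and we may take it to be the identity on $u'\otimes u'$. The difference of the two resulting embeddings into $E_1\otimes E_1$ gives a $+$-stable line of weight $2\mu'-\gamma$. Its $i$-th coordinate is $-\gamma_i<0$, contrary to Lemma~\ref{ldom}.
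\ep

\section{Highest weight constituents}\label{sconst}

Let $X\in\CC$ be a cone of weight $\lambda$. Denote by $T(X)$ the largest $+$-stable subobject of $W(X)$ not containing $u_\lambda$. By Lemma~\ref{lsocle}, it is the preimage of $\TT$ under $X\to A_\lambda$. Dually, denote by $M(X)$ the smallest $-$-stable subobject containing $u_\lambda$.

\begin{lemma}\label{lbistable}
The subobjects $T(X)$ and $M(X)$ are bistable.
\end{lemma}

\bp
By duality it suffices to show that $T=T(X)$ is $-$-stable, and we may assume $X\subset A_\lambda$. Choose $\nu$ with $Tu_\nu=0$. Let $N\subset W(X)$ and $N'\subset N\otimes W(L(\nu))$ be the smallest $-$-stable subobjects containing $T$ and $T\otimes u_\nu$, respectively. The product map kills $N'$, and the top projection maps $N'$ onto $N\otimes u_\nu$.

If $N\ne T$, take $\beta$ of maximal height with $N_\beta\not\subset T$. Then $N'_{\beta+\nu}$ is contained in $N_\beta\otimes u_\nu+T\otimes W(L(\nu))$ and projects onto the first summand. Applying the product map, we get $N_\beta u_\nu\subset\TT$. So $N_\beta\subset T$, a contradiction.
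\ep

Put
$$
V(\lambda)=M(X)/(M(X)\cap T(X)).
$$
This is the image of $M(X)$ in $\bar A_\lambda$, and it does not depend on $X$. It lifts to both $\M^+$ and $\M^-$. Taking a product of the $L_j$ for $X$, we see that $V(\lambda)$ is a bistable subquotient of $\bigotimes_jV(\varpi_j)^{\otimes\lambda_j}$. We say that the weight $\beta$ has \emph{depth} $h(\lambda-\beta)$ in $V(\lambda)$.

Fix $i$ again, and write $V=V(\varpi)$ and $M=M(L)$. Let $V'$ be the sum of the weight components of $V$ other than $u$. By Lemma~\ref{lmono} and its dual, $x\subset V'$. Let $K_1\subset V\otimes V$ be the image of $W(K)\cap(M\otimes M)$. The kernel of the map onto $K_1$ is $+$-stable and does not contain $w$, so $\iota$ descends to a map $K_1\to\bar A_\kappa$. Since $w\subset M\otimes M$, we have $M(K)\subset M\otimes M$. Denote by $Z\subset K_1$ the image of $M(K)$; thus $\iota(Z)=V(\kappa)$. By (a), $\tau$ induces a map $V\otimes u\to K_1$, and
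\begin{equation}\label{etau}
(\tau+\theta(\varpi))(V\otimes u)\subset u\otimes V.
\end{equation}

\begin{lemma}\label{lkey}
We have:
\begin{itemize}
\item[(i)] $K_1\cap(u\otimes V)=0$;
\item[(ii)] $\iota\tau$ is injective on $V'\otimes u$;
\item[(iii)] the top projection $p\colon V\otimes V\to V\otimes u$ maps $Z$ onto $V'\otimes u$.
\end{itemize}
\end{lemma}

\bp
The product $V\otimes V\to\bar A$ kills $K_1$, while by Lemma~\ref{lsocle} it is injective on $u\otimes V$. This gives (i).

The kernel of $\iota\tau\colon W(L)\otimes u\to\bar A_\kappa$ has the form $Y\otimes u$, where $Y$ is $+$-stable, $u\subset Y$ and $x\not\subset Y$. The image of $T(L)\otimes u$ does not have the weight $\kappa$, so $T(L)\subset Y$ by Lemma~\ref{lsocle}. If $Y/T(L)$ were larger than $u$, it would contain a $+$-stable subobject of length two. By Proposition~\ref{pplane} the second weight of this subobject could only be that of $x$. Hence $Y=T(L)+u$, which gives (ii).

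Now apply the equality $Y=T(L)+u$ to $\CC^\op$. It says that $\tau$ factors through a cone $K'$ of weight $\kappa$, a quotient of $L\otimes L$, and that the top projection maps the image of $M(K')$ onto the part of $M\otimes u$ of weight different from $2\varpi$. The morphism $K'\to K$ is nonzero on the top, so this image is $M(K)$. This gives (iii).
\ep

\begin{lemma}\label{lsplit}
The objects $V(\lambda)\in\U$ are semisimple.
\end{lemma}

\bp
We use induction on the depth of a weight component. It suffices to consider $V=V(\varpi)$ and a weight $\beta\ne\varpi$. Map $Z_{\beta+\varpi}$ to $V(\kappa)\oplus(V'\otimes V')$ by $\iota$ and by the projection. Only components of smaller depth occur in the image, so it is semisimple. Let $N$ be the kernel.

The morphism $1+\theta(\varpi)^{-1}\tau p$ maps $N$ into $K_1$, and by \eqref{etau} into $u\otimes V$. So it vanishes on $N$ by Lemma~\ref{lkey}(i). Then $\iota\tau p$ vanishes on $N$, and $p(N)=0$ by (ii). By (iii), $V_\beta\otimes u$ is therefore a quotient of the semisimple object $Z_{\beta+\varpi}/N$.
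\ep

\section{Action of the quantum group}\label{saction}

From now on the $V(\lambda)$ are graded vector spaces, and we use $u$ and $x$ also for basis vectors of the lines. Consider the monoidal category of finite dimensional graded spaces equipped with lifts to both $\M^+$ and $\M^-$. Let $H$ be the bialgebra generated by the matrix coefficients $t_{\xi,y}$ of the $V(\varpi_j)$ in this category and by the coefficients $e^\lambda$ of the lines. Remembering only one of the lifts, we get quotient bialgebras $B^\pm$ of $H$. All three are graded by the left and right weights, those of $\xi$ and $y$.

Let $u^*$ be the top projection. We call the coefficients $t_{u^*,y}$ and $t_{\xi,u}$ the \emph{top row} and the \emph{top column}. Put $a_j=t_{u_j^*,u_j}$.

\begin{lemma}\label{lcoef}
Let $\rho$ be an algebra homomorphism on $H$ such that the $\rho(a_j)$ are invertible. Then all $\rho(t_{\xi,y})$ lie in the algebra generated by the $\rho(a_j)^{-1}$ and the images of the top rows and columns of the $V(\varpi_j)$.
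\end{lemma}

\bp
Let $\xi$ and $y$ be homogeneous, belonging to $V=V(\varpi_i)$, neither of them of weight $\varpi_i$. We use induction on the sum of their depths. By Lemma~\ref{lkey}(iii) there is a homogeneous $z\in Z$ with $pz=y\otimes u$. By (ii) there is a homogeneous functional $\eta$ on $\iota(K_1)$ such that $\eta\iota\tau(y'\otimes u)=-\theta(\varpi)\xi(y')$ for $y'\in V'$. By (i), $\eta\iota$ extends to a homogeneous functional $\zeta$ on $V\otimes V$ vanishing on $u\otimes V$. Then $\zeta(y'\otimes u)=\xi(y')$ by \eqref{etau}. Expanding in $V\otimes V$, we get
$$
t_{\zeta,z}=t_{\xi,y}\,a_i+(\text{products of two coefficients of smaller total depth}).
$$
On the other hand, $t_{\zeta,z}=t_{\eta,\iota z}$ is a coefficient of $V(\kappa)$, with total depth smaller by $2h(\alpha_i)$. So it is a polynomial in coefficients of the $V(\varpi_j)$ of smaller total depth. We can now solve for $\rho(t_{\xi,y})$.
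\ep

In $B^+$ we have $a_j=e^{\varpi_j}$, and the other entries of the top columns vanish. Therefore $B^+$ is generated by the $e^\lambda$ and the top rows. In particular the \emph{degree}, the left weight minus the right weight, is always a sum of simple roots.

Let $N=\bigoplus_\lambda N_\lambda\subset\bar A$ be the subalgebra generated by the $V(\varpi_j)$. The comodule maps
\begin{equation}\label{erow}
N_\lambda\to B^+,\qquad y\mapsto t_{u^*,y},
\end{equation}
are multiplicative up to nonzero scalars, and injective by Lemma~\ref{lsocle}. By (a), the lines $u_j$ commute with the $N_\lambda$. So any finite set of elements of $B^+$ with a common left weight lies in the image of one map \eqref{erow} after multiplication by some $e^\nu$.

Divide $B^+$ by the components of degree outside $\Z\alpha_i$, and put $y_i=t_{u_i^*,x_i}$. By Lemma~\ref{lmono} the quotient has the basis $e^\lambda y_i^n$. Its structure is given by
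$$
e^\lambda y_i=\chi(\alpha_i,\lambda)\,y_ie^\lambda,\qquad \Delta(y_i)=e^{\varpi_i}\otimes y_i+y_i\otimes e^{\varpi_i-\alpha_i},
$$
where the first relation expresses that $c\colon S_i\otimes u_\lambda\to u_\lambda\otimes S_i$ is a morphism. By \eqref{echi} this is the same bialgebra as the one obtained from $\RR_v$. We can therefore transport to it the functionals $E_i^{(n)}$. They act on all $B^+$-comodules, satisfy the usual coproduct and divided power relations, and $E_ix_i=u_i$. Dually, $B^-$ gives operators $F_i^{(n)}$ with the usual coproduct and $F_iu_i=x_i$.

\begin{lemma}\label{lgen}
A graded subspace of a $B^+$-comodule is a subcomodule if it is invariant under all $E_i^{(n)}$. The same holds for $B^-$ and the $F_i^{(n)}$.
\end{lemma}

\bp
The bihomogeneous elements of $B^+$ annihilated by all words in the $E_i^{(n)}$ span a coideal $I$, and it suffices to show that $I=0$. This coideal has no components with degree in $\Z\alpha_i$, for any $i$. If $I\ne0$, take a nonzero bihomogeneous $f\in I$ whose degree $\gamma$ has minimal height, and let $\lambda$ be its left weight. By minimality,
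$$
\Delta(f)=e^\lambda\otimes f+f\otimes e^{\lambda-\gamma}.
$$
So $e^\lambda$ and $f$ span a subcomodule. After multiplication by some $e^\nu$ it corresponds, under \eqref{erow}, to a $+$-stable subobject of $N$ of length two. This contradicts Proposition~\ref{pplane}. The second statement is dual.
\ep

\begin{proposition}\label{pmodule}
With the operators $E_i^{(n)}$ and $F_i^{(n)}$, the space $V(\lambda)$ is the module $L_v(\lambda)$.
\end{proposition}

\bp
We first check the commutation relations between the $E_i^{(n)}$ and the $F_j^{(m)}$, for a fixed pair $i,j$, possibly equal. Consider the free algebra on these generators and the weight idempotents, with the usual coproduct. Let $\Lambda$ be the convolution algebra of finite sums of bihomogeneous functionals on it. Let $\Lambda_0\subset\Lambda$ be the subalgebra of functionals vanishing on the kernel of the map to the quantum group. Our operators define a homomorphism $\rho\colon H\to\Lambda$.

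Each entry of the top row or column of $V(\varpi_l)$ is mapped into $\Lambda_0$. Indeed, if $i=j$, then only the weights in $\varpi_l+\Z\alpha_i$ contribute, and there the operators act as in $L_v(\varpi_l)$. If $i\ne j$, then for weight reasons the top row vanishes on words involving $F_j^{(m)}$, and the top column vanishes on words involving $E_i^{(n)}$. On the remaining words they again agree with those of $L_v(\varpi_l)$. Furthermore, $\rho(a_l)$ is invertible in $\Lambda_0$: its inverse is given by a geometric series, which terminates on every word. By Lemma~\ref{lcoef}, all coefficients are mapped into $\Lambda_0$. So the relations hold.

These relations allow one to move all operators $E$ to the right of all operators $F$. Hence the coefficient $t_{u^*,u}$ takes the same values on all words for $V(\varpi_l)$ and for $L_v(\varpi_l)$. By Lemmas~\ref{lsocle} and~\ref{lgen}, every nonzero graded invariant subspace of $V(\lambda)$ contains $u$, and $u$ generates $V(\lambda)$. Two simple modules with a common nonzero coefficient are isomorphic, so $V(\varpi_l)\cong L_v(\varpi_l)$. Finally, $V(\lambda)$ is a subquotient of a tensor product of these modules, and it is simple with highest weight $\lambda$.
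\ep

\section{The equivalence}\label{sequiv}

\bp[Proof of Theorem~\ref{tmain}]
We first compare $v$ with $v_0$. Let $\alpha_i$ be short. By Lemma~\ref{lmono} and its dual, all weights $n\varpi_i-m\alpha_i$ of $W(L(n\varpi_i))$ survive in $V(n\varpi_i)$. So the simple modules over quantum $\mathfrak{sl}_2$ at $v$ and at $v_0$ have the same characters. The least $n$ for which the simple module of highest weight $n$ has dimension less than $n+1$ is the least $n$ for which $[n]$ vanishes. Hence either no quantum integer vanishes at $v$ or at $v_0$, or $v^2$ and $v_0^2$ have the same finite order. In the second case $v^2=v_0^{2m}$ with $m$ prime to the order of $v_0$. Since we were free to choose either square root in Section~\ref{sroots}, we may assume that $v=v_0^m$. Thus Lemma~\ref{lS} applies.

Let the Weyl module of weight $\lambda$ be simple for $v_0$, and hence for $v$. Then $V(\lambda)$ and $W(L(\lambda))$ have the same length by Proposition~\ref{pmodule} and (W1). In particular,
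$$
M(L(\lambda))=W(L(\lambda)),\qquad T(L(\lambda))=0 .
$$
Now let $X\subset A_\mu$ be nonzero of finite length, and put $T=T(X)$. By (S) we can choose $\lambda$ as above with $Tu_\lambda=0$. The object $T$ is $-$-stable by Lemma~\ref{lbistable}, and rigid in $\M^-$ by Lemma~\ref{lfinite}. So its right annihilator in $W(L(\lambda))$ is the kernel of a morphism in $\M^-$. It contains $u_\lambda$, hence it is all of $W(L(\lambda))$. Since \eqref{eadj} is injective, $T=0$.

In particular $T(L_i)=0$, and dually $M(L_i)=W(L_i)$. Therefore $W(L_i)=V(\varpi_i)$. As the $L_i$ generate $\CC$, we obtain an exact faithful monoidal functor
$$
W\colon\CC\to\RR_v,\qquad W(L(\lambda))\cong L_v(\lambda).
$$

We claim that every submodule $Y\subset W(X)$ comes from a subobject of $X$. By Lemma~\ref{lgen} it is $-$-stable. By (b) there are a finite length cone $X'\subset A_\nu$ and a subobject $Z\subset X\otimes X'$ such that $(1\otimes u^*)W(Z)=Y$. Let $N$ be the image of $W(Z)$ in $(W(X)/Y)\otimes W(X')$. It is a submodule killed by $1\otimes u^*$. Suppose it contains a nonzero vector, and consider a nonzero component of this vector whose first factor has a weight $\beta$ of minimal height. Since $T(X')=0$, the coproduct formula shows that a suitable word in the $E_i^{(n)}$ produces a nonzero component in $(W(X)/Y)_\beta\otimes u$. This is impossible, so $W(Z)\subset Y\otimes W(X')$. The image of the adjoint morphism $Z\otimes X'^*\to X$ is then the required subobject.

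Applying the claim to graphs of morphisms, we see that $W$ is full. Its essential image is closed under subquotients and contains the simple modules. By Lemma~\ref{lS}, $W$ is an equivalence.

It remains to compare the braidings. By (W2) and \eqref{echi}, they agree on the product of a lowest weight vector of $L_v(\mu)$ and a highest weight vector of $L_v(\lambda)$. This vector generates the tensor product. So they agree on all pairs of simple objects, and then everywhere by naturality and the hexagon identities. Undoing the twist by $\omega^{-1}$, we obtain the theorem.
\ep

In characteristic zero the theorem gives a complete list.

\begin{corollary}
Assume $\operatorname{char}k=0$, and let $v_0$ be a root of unity with $v_0^2\ne1$. The braided tensor categories that are generated by their simple objects and have the Grothendieck ring of $\RR_{v_0}$ are exactly the categories $\RR_v^\omega$ with $v$ of the same order as $v_0$.
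\end{corollary}

\bp
One inclusion is the theorem. For the other, $v$ and $v_0$ are conjugate under an automorphism of $k$, and twisting does not change the Grothendieck ring. Generation by simple objects follows from Lemma~\ref{lS}.
\ep

For $v_0=1$ we get the following.

\begin{corollary}
Let $G$ be a simply connected simple algebraic group over $k$. Let $\CC$ be a braided tensor category that is generated by its simple objects and has the Grothendieck ring of $\Rep G$. If $\operatorname{char}k>0$, then $\CC\simeq(\Rep G)^\omega$ for a quadratic form $\omega$ on $P/Q$. If $\operatorname{char}k=0$, then $\CC$ is semisimple and $\CC\simeq\RR_v^\omega$, where $v^2=1$ or $v$ is not a root of unity.
\end{corollary}

In particular, in positive characteristic a group of type $G_2$, $F_4$ or $E_8$, where $P=Q$, has exactly one braided categorification of its Grothendieck ring generated by simple objects.

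\begin{remark}
The braiding is used throughout the proof, and we make no claim about categories without one. For roots of unity in positive characteristic that are not covered by the references in Section~\ref{sstat}, condition (S) remains a hypothesis of the theorem.
\end{remark}

\begin{thebibliography}{99}

\bibitem{APW} H. H. Andersen, P. Polo and K. Wen, \emph{Representations of quantum algebras}, Invent. Math. \textbf{104} (1991), 1--59.

\bibitem{AW} H. H. Andersen and K. Wen, \emph{Representations of quantum algebras. The mixed case}, J. Reine Angew. Math. \textbf{427} (1992), 35--50.

\bibitem{AZ} M. Artin and J. J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. \textbf{109} (1994), 228--287.

\bibitem{CGY} T. Creutzig, T. Gannon and J. Yang, \emph{Classification and VOA reconstruction of braided fusion categories of type $\mathfrak{sl}_N$}, arXiv:2611.41450.

\bibitem{CLR} T. Creutzig, S. Lentner and M. Rupert, \emph{An algebraic theory for logarithmic Kazhdan--Lusztig correspondences}, arXiv:2306.11492.

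\bibitem{De} P. Deligne, \emph{Cat\'egories tannakiennes}, in: The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990, 111--195.

\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem{FZ} S. Fomin and A. Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. \textbf{12} (1999), 335--380.

\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem{KLV} D. Kazhdan, M. Larsen and Y. Varshavsky, \emph{The Tannakian formalism and the Langlands conjectures}, Algebra Number Theory \textbf{8} (2014), 243--256.

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Tensor structures arising from affine Lie algebras. III, IV}, J. Amer. Math. Soc. \textbf{7} (1994), 335--381, 383--453.

\bibitem{KW} D. Kazhdan and H. Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. \textbf{16}, Part 2 (1993), 111--136.

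\bibitem{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{MW} L. Martirosyan and H. Wenzl, \emph{Reconstruction of tensor categories of type $G_2$}, arXiv:2510.09922.

\bibitem{Ne} C. Negron, \emph{Revisiting the Steinberg representation at arbitrary roots of $1$}, arXiv:2306.14453.

\bibitem{NT} S. Neshveyev and L. Tuset, \emph{Symmetric invariant cocycles on the duals of $q$-deformations}, Adv. Math. \textbf{227} (2011), 146--169.

\bibitem{TW} I. Tuba and H. Wenzl, \emph{On braided tensor categories of type $BCD$}, J. Reine Angew. Math. \textbf{581} (2005), 31--69.

\end{thebibliography}

\end{document}
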